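\documentclass[11pt]{article}
\usepackage{fullpage,amsthm,amsmath,amsfonts,amssymb}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\ran}{ran}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}

\title{\Large A leading coefficient formula for the von Neumann rank, and L\"uck's twisting conjecture for groups with the Haagerup property}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
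L\"uck asked whether twisting by a finite-dimensional representation, not necessarily unitary, multiplies $L^2$-Betti numbers by the dimension of the representation. This is known for sofic groups and for locally indicable groups. We prove it for every representation of every group with the Haagerup property, and show that it passes to extensions with Haagerup quotient. For arbitrary groups, we prove it for all representations which factor through a locally compact group with the Haagerup property. These results come from a formula, valid for every countable group, which expresses the von Neumann rank as the expected dimension of a space of leading coefficients with respect to a Gaussian random order. For groups with the Haagerup property the formula involves only finite matrices, and it also yields Jaikin-Zapirain's independence conjecture and the algebraic eigenvalue property. The twisting conjecture in full generality is not settled here.
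\end{abstract}

The $L^2$-Betti numbers of a complex with an action of a group $G$ are computed from the von Neumann ranks $\rk_G(A)$ of matrices $A=\sum_s A_s s$ over the group algebra $\C G$~\cite{Luc02}. Such a matrix can be twisted by a representation $\sigma:G\to\GL_k(\C)$, which produces
\[
A_\sigma:=\sum_s \big(A_s\otimes\sigma(s)\big)\,s.
\]
L\"uck~\cite[Question~0.1]{Luc18} asked when
\begin{equation}\label{eq:Twist}
\rk_G(A_\sigma)=k\cdot\rk_G(A)\quad\text{for all matrices $A$ over $\C G$}.
\end{equation}
The assertion that this always holds is L\"uck's twisting conjecture, as formulated in~\cite[Conjecture~2]{BJ}. It arises in the definition of twisted $L^2$-torsion and in the computation of $L^2$-Betti numbers of fibrations. For unitary $\sigma$ it is Fell's absorption principle. For general $\sigma$ the operator which intertwines $A_\sigma$ and $A\otimes 1$ is unbounded, and it need not take square-summable solutions of one equation to square-summable solutions of the other.

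L\"uck proved~\eqref{eq:Twist} for torsion-free elementary amenable groups, and for residually finite groups when $\sigma$ factors through $\Z^d$~\cite{Luc18}. Kielak and Sun proved it for locally indicable groups~\cite{KS}, building on the algebraic description of the rank by Jaikin-Zapirain and L\'opez-\'Alvarez~\cite{JL20}. Boschheidgen and Jaikin-Zapirain proved it for sofic groups~\cite{BJ}, by reduction modulo primes and the approximation theorem of~\cite{Jai19}. At that time no group was known to lie outside the last class. Non-sofic groups are now known to exist~\cite{OAI26}, including torsion-free and hyperbolic ones~\cite{FF26,ST26}, so that finite approximation cannot by itself settle the conjecture.

We give an argument which uses no approximation of the group. Recall that $G$ has the Haagerup property if it has a metrically proper isometric action on a Hilbert space. We will show that~\eqref{eq:Twist} holds in each of the following cases (Theorems~\ref{T:Controlled} and~\ref{T:Extension}):
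\begin{enumerate}
\item $G$ has the Haagerup property, and $\sigma$ is arbitrary;
\item more generally, $G$ has a normal subgroup $N$ such that $G/N$ has the Haagerup property and~\eqref{eq:Twist} holds for $\sigma|_N$, for instance because $N$ is sofic;
\item $G$ is arbitrary, and $\sigma$ is bounded on the sublevel sets of some conditionally negative definite function on $G$. This is so whenever $\sigma$ factors through a locally compact group with the Haagerup property.
\end{enumerate}
The first case includes Thompson's groups $T$ and $V$, the simple groups of Burger and Mozes, and all groups acting properly on CAT(0) cube complexes. We do not obtain the whole conjecture. Property~(T) obstructs the method, see Remark~\ref{R:T}.

The proofs rest on one formula. A conditionally negative definite function $\psi$ on $G$ is the variance of a Gaussian field $\varphi:G\to\R$ with stationary increments, which orders $G$ at random. Suppose for the moment that $\psi\geq1$ away from the identity $e$. Consider the vectors $Av$ which vanish at all points other than $e$ below some positive level of $\varphi$, where $\psi$ is required to be bounded on the support of $v$. Their values at $e$ form a finite-dimensional space $D_A(\varphi)$, and we show in Theorem~\ref{T:Formula} that
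\begin{equation}\label{eq:Intro}
\rk_G(A)=\E\,\dim_\C D_A(\varphi).
\end{equation}
If $\psi$ is proper, only finitely supported vectors occur on the right. This provides, for groups with the Haagerup property, an algebraic description of the rank of the kind suggested in the introduction of~\cite{BJ}. As a further consequence we obtain for these groups the independence conjecture of~\cite{Jai19}, which says that the rank does not depend on how the field of coefficients is embedded in $\C$ (Theorem~\ref{T:Independence}).

Counting a dimension by leading terms is the principle behind Gr\"obner bases, and averaging over a random order goes back to Kieffer's formula for entropy~\cite{Kie75}. For amenable groups, the rank is computed by finite truncations~\cite{Ele06}. Our substitute for these truncations comes from the invariant measures which underlie Brown--Resnick processes~\cite{KSH09}, and which appear in ergodic theory as Maharam extensions of nonsingular Gaussian actions~\cite{AIM21}. The main step is to count leading coefficients for the order given by $\varphi-t\psi/2$ with $t>0$ small, and then to regard the resulting vectors in the order given by $\varphi$. In the second order their distant parts lie far above the leading term and can be discarded.

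Section~\ref{S:Prelim} fixes notation. In Section~\ref{S:Heights} we introduce the random height functions, and in Section~\ref{S:Formula} we prove~\eqref{eq:Intro}. The twisting conjecture is treated in Section~\ref{S:Twisting}, and changes of the coefficient field in Section~\ref{S:Coefficients}.

\section{Preliminaries}\label{S:Prelim}
Discrete groups are assumed countable. This is no restriction, since the rank of a matrix can be computed in any subgroup containing its support. We write $\chi_X$ for multiplication by the indicator function of $X\subseteq G$, and $\lambda_x$ for left translation, $(\lambda_xv)(g)=v(x^{-1}g)$. A bounded operator $T:\ell^2(G)^n\to\ell^2(G)^m$ has matrix entries $T(g,g')\in M_{m\times n}(\C)$. For a closed subspace $L\subseteq\ell^2(G)^m$ with orthogonal projection $P_L$, we put
\[
d(L):=\Tr P_L(e,e)\in[0,m].
\]
This quantity is monotone in $L$, additive over orthogonal sums, and continuous along increasing unions.

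A matrix $A=\sum_{s\in S}A_ss\in M_{m\times n}(\C G)$, where $S\subseteq G$ is finite and contains $e$, acts by
\[
(Av)(g)=\sum_{s\in S}A_s\,v(gs),\quad v\in\ell^2(G)^n.
\]
It commutes with left translations. Its \emph{von Neumann rank} is
\[
\rk_G(A):=d(\overline{\ran A})=d(\overline{\ran A^*}).
\]
For the basic properties of this rank and of the dimension of Hilbert modules we refer to~\cite[Chapter~1]{Luc02}.

\begin{defn}
A representation $\sigma:G\to\GL_k(\C)$ satisfies the twisting formula if~\eqref{eq:Twist} holds. The group $G$ satisfies the independence conjecture if $\rk_G(\iota_1A)=\rk_G(\iota_2A)$ for every field $K$, every matrix $A$ over $KG$, and any two embeddings $\iota_1,\iota_2:K\to\C$.
\end{defn}

The following known results will serve only as input for our statements about extensions.

\begin{thm}\label{T:Known}
If $G$ is sofic~\cite{BJ,Jai19} or locally indicable~\cite{KS,JL20}, then all its finite-dimensional complex representations satisfy the twisting formula, and $G$ satisfies the independence conjecture.
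\end{thm}

\begin{defn}
A function $\psi:G\to[0,\infty)$ is conditionally negative definite if there is a map $b$ from $G$ to a real Hilbert space with $b(e)=0$ and
\[
\|b(g)-b(g')\|^2=\psi(g^{-1}g'),\quad g,g'\in G.
\]
A subset of $G$ is $\psi$-bounded if $\psi$ is bounded on it. A second countable locally compact group has the Haagerup property if it admits a continuous proper conditionally negative definite function.
\end{defn}

Such a function satisfies $\psi(g^{-1})=\psi(g)$, and $\sqrt\psi$ is subadditive. In particular its zero set is a subgroup, and $XS$ is $\psi$-bounded whenever $X$ is $\psi$-bounded and $S$ is finite. Sums and pullbacks of conditionally negative definite functions are again of this type, and so is the indicator function of $G\setminus\{e\}$, for which one takes $b(g)=(\delta_g-\delta_e)/\sqrt2$.

Groups with the Haagerup property include amenable groups, the Lie groups $\mathrm{SO}(n,1)$ and $\mathrm{SU}(n,1)$, and groups acting metrically properly on spaces with walls, such as products of trees and CAT(0) cube complexes. The class is closed under finite products and closed subgroups. See~\cite{CCJJV01} for these facts. It also contains Thompson's groups~\cite{Far03} and all countable subgroups of $\GL_2(\C)$ with the discrete topology~\cite{GHW05}.

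Finally, we recall the dimension attached to an action of $G$ on a $\sigma$-finite measure space $(\mathcal X,\nu)$ which preserves $\nu$. By a \emph{field} we mean a uniformly bounded, weakly measurable family of operators $T_h:\ell^2(G)^n\to\ell^2(G)^m$, $h\in\mathcal X$, such that $T_{x\cdot h}=\lambda_xT_h\lambda_x^{-1}$. A family $L=(L_h)$ of closed subspaces whose projections form a field has dimension
\[
\dim_\nu L:=\int_{\mathcal X} d(L_h)\,d\nu(h)\in[0,\infty].
\]
Kernel projections, range projections and polar parts of fields are fields. Since $T_h(g,e)=T_{g^{-1}\cdot h}(e,g^{-1})$, the invariance of $\nu$ gives
\[
\int\Tr\,(T_h^*T_h)(e,e)\,d\nu(h)=\int\Tr\,(T_hT_h^*)(e,e)\,d\nu(h).
\]
Applying this to the polar part of $T$, we obtain
\begin{equation}\label{eq:Polar}
\rk_\nu(T):=\dim_\nu\overline{\ran T}=\dim_\nu(\ker T)^\perp=\rk_\nu(T^*).
\end{equation}

\section{Random height functions}\label{S:Heights}
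Let us fix a conditionally negative definite function $\psi$ on $G$. Let $(\varphi(g))_{g\in G}$ be the centred real Gaussian field with covariance
\[
\E\,\varphi(g)\varphi(g')=\langle b(g),b(g')\rangle=\tfrac12\big(\psi(g)+\psi(g')-\psi(g^{-1}g')\big).
\]
Thus $\varphi(e)=0$, and for each $x\in G$ the field $g\mapsto\varphi(xg)-\varphi(x)$ has the same law as $\varphi$.

We regard $\mathcal X=\R^G$ as a space of height functions, on which $G$ acts by $(x\cdot h)(g)=h(x^{-1}g)$. For $t\geq0$, define a $\sigma$-finite measure $\nu_t$ on $\mathcal X$ by
\begin{equation}\label{eq:Nu}
\int F\,d\nu_t:=\int_\R\E\,F\Big(a+\varphi-\frac t2\psi\Big)\,e^{-ta}\,da,\quad F\geq0.
\end{equation}
Here $a=h(e)$ is the height of the identity. The next lemma is the computation behind the stationarity of Brown--Resnick processes~\cite{KSH09}, see also~\cite{AIM21}.

\begin{lem}\label{L:Invariant}
For every $t\geq0$, the measure $\nu_t$ is $G$-invariant.
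\end{lem}
\begin{proof}
Fix $x\in G$, and write $f:=\varphi-\frac t2\psi$ and $f_x(g):=f(xg)-f(x)$. If $h=a+f$, then $x^{-1}\cdot h=a+f(x)+f_x$. Substituting $a$ for $a+f(x)$ gives
\[
\int F(x^{-1}\cdot h)\,d\nu_t(h)=\int_\R\E\big[e^{tf(x)}F(a+f_x)\big]\,e^{-ta}\,da.
\]
The weight $e^{tf(x)}=\exp(t\varphi(x)-\frac{t^2}2\psi(x))$ has mean one. By the Cameron--Martin formula, its effect is to shift the mean of $\varphi(g)$ by $t\,\E\,\varphi(g)\varphi(x)$, leaving the covariance unchanged. Under the weighted law, $f(g)$ therefore has mean $\frac t2(\psi(x)-\psi(x^{-1}g))$, so that $f_x$ is Gaussian with mean $-\frac t2\psi$ and with the covariance of $\varphi$. Hence $\E[e^{tf(x)}F(a+f_x)]=\E\,F(a+f)$.
\end{proof}

The rank of a field can be computed one layer of heights at a time, as in row reduction.

\begin{lem}\label{L:Layers}
Let $\nu$ be one of the measures $\nu_t$, let $\delta>0$, and let $T$ be a field such that the range of $T_h$ is supported in $\{h\geq0\}$. For integers $j\geq0$ put
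\[
K_h^j:=\ker\big(\chi_{\{h<j\delta\}}T_h\big),\qquad M_h^j:=\overline{\chi_{\{j\delta\leq h<(j+1)\delta\}}T_hK_h^j}.
\]
Then, with $j(h):=\lfloor h(e)/\delta\rfloor$,
\[
\rk_\nu(T)=\int_{\{h(e)\geq0\}}d\big(M_h^{j(h)}\big)\,d\nu(h).
\]
\end{lem}
\begin{proof}
The spaces $K_h^j$ decrease from the whole domain of $T_h$ to $\ker T_h$. Hence $(\ker T_h)^\perp$ is the orthogonal sum of the spaces $K_h^j\ominus K_h^{j+1}$. The operator $\chi_{\{j\delta\leq h<(j+1)\delta\}}T_hP_{K_h^j}$ has closed range space $M_h^j$, in the sense that this is the closure of its range, and the orthogonal complement of its kernel is $K_h^j\ominus K_h^{j+1}$. These operators form a field for each $j$, so~\eqref{eq:Polar} gives $\rk_\nu(T)=\sum_j\dim_\nu M^j$. Finally, $d(M_h^j)=0$ unless $j\delta\leq h(e)<(j+1)\delta$.
\end{proof}

\section{Leading coefficients}\label{S:Formula}
In this section we fix $A\in M_{m\times n}(\C G)$ and a subgroup $N\subseteq G$, and we assume that
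\begin{equation}\label{eq:Gap}
\psi=0\ \text{ on }N,\qquad\psi\geq1\ \text{ on }G\setminus N.
\end{equation}
Almost surely $\varphi$ is constant on each coset $gN$, and vanishes exactly on $N$. We discard the null set where this fails. The case $N=\{e\}$ already contains the whole argument.

\begin{defn}\label{D:Leading}
For $\eta>0$, call $v\in\ell^2(G)^n$ $\eta$-admissible if its support is $\psi$-bounded and
\[
(Av)(g)=0\quad\text{for all }g\in G\setminus N\text{ with }\varphi(g)<\eta.
\]
Let $D_A^\eta(\varphi)\subseteq\ell^2(N)^m$ be the closure of $\{\chi_NAv: v\text{ is $\eta$-admissible}\}$. These spaces increase as $\eta$ decreases. The closure $D_A(\varphi)$ of their union is the space of leading coefficients of $A$.
\end{defn}

The admissible vectors supported in $\{\psi\leq R\}$ form the kernel of an operator which depends measurably on $\varphi$. Taking ranges and increasing limits shows that $d(D_A^\eta(\varphi))$ and $d(D_A(\varphi))$ are measurable. If $N=\{e\}$, then $D_A(\varphi)$ is a subspace of $\C^m$ and $d(D_A(\varphi))$ is its ordinary dimension.

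We first bound the number of leading coefficients from above, using the measure $\nu_0$.

\begin{prop}\label{P:Upper}
We have $\E\,d(D_A(\varphi))\leq\rk_G(A)$.
\end{prop}
\begin{proof}
Fix $\eta>0$ and a positive integer $J$. Put $U_h:=\{0\leq h<J\eta\}$, and apply Lemma~\ref{L:Layers} with $\nu=\nu_0$ and $\delta=\eta$ to the field $T_h:=\chi_{U_h}A$.

Let $h=a+\varphi$ with $j\eta\leq a<(j+1)\eta$ and $0\leq j<J$. Every point with $h<(j+1)\eta$ has $\varphi<\eta$. If $v$ is $\eta$-admissible, then $Av$ vanishes at all such points outside $N$, and $N$ itself lies in the $j$th layer. Thus $v\in K_h^j$ and $\chi_NAv\in M_h^j$. It follows that $D_A^\eta(\varphi)\subseteq M_h^j$, whence
\begin{equation}\label{eq:Up1}
\rk_{\nu_0}(T)\geq J\eta\cdot\E\,d(D_A^\eta(\varphi)).
\end{equation}

On the other hand, the range of $T_h^*=A^*\chi_{U_h}$ is contained in $\ran A^*$ and is supported in $U_hS$. So $d(\overline{\ran T_h^*})$ is at most $\rk_G(A)$, and it is zero unless $0\leq a+\varphi(s^{-1})<J\eta$ for some $s\in S$. By~\eqref{eq:Polar},
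\begin{equation}\label{eq:Up2}
\rk_{\nu_0}(T)\leq\rk_G(A)\Big(J\eta+2\,\E\max_{s\in S}|\varphi(s^{-1})|\Big).
\end{equation}
Compare~\eqref{eq:Up1} with~\eqref{eq:Up2}, divide by $J\eta$ and let $J\to\infty$. Then let $\eta\to0$, using monotone convergence.
\end{proof}

For the opposite inequality we use $\nu_t$ with $t>0$. The set $\{h(e)\geq0\}$ then has finite measure, while the law of $\varphi$ in~\eqref{eq:Nu} is the same as before.

\begin{prop}\label{P:Lower}
We have $\E\,d(D_A(\varphi))\geq\rk_G(A)$.
\end{prop}
\begin{proof}
This time put
\[
U_h:=\{h\geq0\},\qquad U_h^\circ:=\{y\in G:yS^{-1}\subseteq U_h\},\qquad T_h:=A\chi_{U_h^\circ}.
\]
The operator $A$ maps vectors supported in $U_h^\circ$ to vectors supported in $U_h$, so Lemma~\ref{L:Layers} applies to $T$. For $t>0$, the restriction of $t\nu_t$ to $\{h(e)\geq0\}$ is a probability measure. It is the law of
\[
h=a+\varphi-\frac t2\psi,
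\]
where $a$ is exponentially distributed with mean $1/t$ and independent of $\varphi$.

We begin by showing that
\begin{equation}\label{eq:Low1}
\liminf_{t\to0}\,t\cdot\rk_{\nu_t}(T)\geq\rk_G(A).
\end{equation}
Let $F\subseteq G$ be finite. As $t\to0$, we have $a\to\infty$ in probability, so the probability that $F\subseteq U_h^\circ$ tends to one. On this event $\ran T_h$ contains $A\ell^2(F)^n$. Hence the left side of~\eqref{eq:Low1} is at least $d(A\ell^2(F)^n)$, which increases to $\rk_G(A)$ as $F$ exhausts $G$.

Now fix $t>0$ and take $\delta=t/4$ in Lemma~\ref{L:Layers}. Let $h=a+\varphi-\frac t2\psi$ with $a\geq0$, and let $j=\lfloor a/\delta\rfloor$. We claim that
\begin{equation}\label{eq:Low2}
\chi_NM_h^j\subseteq D_A(\varphi).
\end{equation}
Since $h=a$ on $N$, the subgroup $N$ lies in the $j$th layer. It therefore suffices to show that $\chi_NAv\in D_A(\varphi)$ whenever $v\in\ell^2(G)^n$ is supported in $U_h^\circ$ and $Av$ vanishes on $\{h<j\delta\}$.

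If $g\notin N$ and $\varphi(g)<\delta$, then by~\eqref{eq:Gap},
\[
h(g)<a+\delta-\frac t2=a-\delta<j\delta,
\]
and so $(Av)(g)=0$. Thus $v$ satisfies the vanishing condition for $\delta$-admissibility, and it remains to cut down its support. The set
\[
Z:=\{g\in U_h:\varphi(g)<\delta\}
\]
contains $N$. It is $\psi$-bounded, because
\begin{equation}\label{eq:Key}
\frac t2\psi(g)\leq a+\varphi(g)<a+\delta,\quad g\in Z.
\end{equation}
Let $v':=\chi_{ZS}v$, which has $\psi$-bounded support. On $Z$ we have $Av'=Av$, since $(Av)(g)$ depends only on the values of $v$ on $gS$. Outside $U_h$ both $Av'$ and $Av$ vanish, since $v'$ and $v$ are supported in $U_h^\circ$. Hence $Av'=Av$ on all of $\{\varphi<\delta\}$. This shows that $v'$ is $\delta$-admissible and that $\chi_NAv'=\chi_NAv$, proving~\eqref{eq:Low2}.

By~\eqref{eq:Low2}, the space $M_h^j$ is contained in $D_A(\varphi)\oplus\ell^2(G\setminus N)^m$, so $d(M_h^j)\leq d(D_A(\varphi))$. Lemma~\ref{L:Layers} now gives
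\[
t\cdot\rk_{\nu_t}(T)\leq\int_0^\infty\E\,d(D_A(\varphi))\,te^{-ta}\,da=\E\,d(D_A(\varphi))
\]
for every $t>0$. Together with~\eqref{eq:Low1}, this completes the proof.
\end{proof}

The two propositions combine to the main formula.

\begin{thm}\label{T:Formula}
Let $G$ be a countable group, $N$ a subgroup, and $\psi$ a conditionally negative definite function satisfying~\eqref{eq:Gap}, with Gaussian field $\varphi$. For every matrix $A$ over $\C G$,
\[
\rk_G(A)=\E\,d(D_A(\varphi)).
\]
\end{thm}

Suppose now that $N$ is normal and that $G/N$ has the Haagerup property. Take a proper conditionally negative definite function on $G/N$, add the indicator function of the complement of the identity, and let $\psi$ be the pullback to $G$. Then~\eqref{eq:Gap} holds, and each set $B_R:=\{\psi\leq R\}$ is a finite union of cosets of $N$.

For finite unions of cosets $X$ and $Y$, write
\[
A[X,Y]:=\chi_XA\chi_Y:\ell^2(Y)^n\to\ell^2(X)^m.
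\]
This is a matrix over $\C N$. Explicitly, choose coset representatives $x_i$, and identify $\ell^2(Nx_i)$ with $\ell^2(N)$. The $(i,j)$ block of $A[X,Y]$ is then
\begin{equation}\label{eq:Block}
\sum_{s\in S,\ x_isx_j^{-1}\in N}A_s\,(x_isx_j^{-1}).
\end{equation}

\begin{cor}\label{C:Finite}
In this situation, put $X_R(\varphi):=B_RS^{-1}\cap\{\varphi<0\}$. Then
\begin{equation}\label{eq:Finite}
\rk_G(A)=\lim_{R\to\infty}\E\Big(\rk_N A\big[X_R(\varphi)\cup N,B_R\big]-\rk_N A\big[X_R(\varphi),B_R\big]\Big).
\end{equation}
\end{cor}
\begin{proof}
If $v$ is supported in $B_R$, then $Av$ is supported in $B_RS^{-1}$. On $B_RS^{-1}\setminus N$ the field $\varphi$ takes finitely many values, none of which is zero. Hence such a vector $v$ is $\eta$-admissible for some $\eta>0$ if and only if it lies in $\ker A[X_R(\varphi),B_R]$. It follows that $D_A(\varphi)$ is the closure of the increasing union of the Hilbert $N$-modules
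\[
D_R:=\overline{\chi_NA\big(\ker A[X_R(\varphi),B_R]\big)}.
\]
The number $d(D_R)$ is the von Neumann dimension of $D_R$ over $N$. By additivity of this dimension,
\[
d(D_R)=\dim_N\ker A[X_R(\varphi),B_R]-\dim_N\ker A[X_R(\varphi)\cup N,B_R],
\]
which is the difference of ranks in~\eqref{eq:Finite}. Now apply Theorem~\ref{T:Formula} and monotone convergence.
\end{proof}

When $G$ itself has the Haagerup property we may take $N=\{e\}$. For each $R$, the expectation in~\eqref{eq:Finite} is then a finite linear combination of ranks of finite complex matrices, with weights that do not depend on the coefficients $A_s$.

\section{Twisted $L^2$-Betti numbers}\label{S:Twisting}
The unbounded intertwiner mentioned in the introduction causes no difficulty on sets where $\sigma$ is bounded, and Theorem~\ref{T:Formula} allows us to stay within such sets.

\begin{thm}\label{T:Controlled}
Let $G$ be a countable group and $\sigma:G\to\GL_k(\C)$ a representation. Suppose that there is a conditionally negative definite function $\psi$ on $G$ such that $\|\sigma(\cdot)\|$ is bounded on every $\psi$-bounded set. Then $\sigma$ satisfies the twisting formula.

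In particular, this holds if $\sigma=\rho\circ\pi$, where $\pi:G\to H$ is a homomorphism to a locally compact group with the Haagerup property and $\rho$ is a continuous representation of $H$. It holds for every $\sigma$ if $G$ has the Haagerup property.
\end{thm}
\begin{proof}
Adding the indicator function of $G\setminus\{e\}$ to $\psi$ does not change the $\psi$-bounded sets, so we may assume~\eqref{eq:Gap} with $N=\{e\}$. For a function $v$ on $G$ with values in $\C^n\otimes\C^k$ or $\C^m\otimes\C^k$, define
\[
(\Theta v)(g):=(1\otimes\sigma(g))\,v(g).
\]
Since $\sigma(g)\sigma(s)=\sigma(gs)$, we have the pointwise identity
\[
\Theta A_\sigma v=(A\otimes1_k)\Theta v.
\]
Because $\psi(g^{-1})=\psi(g)$, both $\sigma(g)$ and $\sigma(g)^{-1}$ are bounded on $\psi$-bounded sets. Hence $\Theta$ is a bijection of the space of square-summable functions with $\psi$-bounded support. It also preserves zero sets and values at $e$. So it maps the $\eta$-admissible vectors for $A_\sigma$ onto those for $A\otimes1_k$, and
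\[
D_{A_\sigma}(\varphi)=D_{A\otimes1_k}(\varphi)=D_A(\varphi)\otimes\C^k.
\]
Taking expected dimensions, Theorem~\ref{T:Formula} gives~\eqref{eq:Twist}.

If $\sigma=\rho\circ\pi$, let $\psi$ be the pullback of a continuous proper conditionally negative definite function on $H$. The image under $\pi$ of a $\psi$-bounded set is relatively compact, and $\rho$ is bounded on it. For the last assertion take $H=G$.
\end{proof}

\begin{thm}\label{T:Extension}
Let $N$ be a normal subgroup of a countable group $G$ such that $G/N$ has the Haagerup property, and let $\sigma:G\to\GL_k(\C)$ be a representation. If $\sigma|_N$ satisfies the twisting formula, then so does $\sigma$.
\end{thm}
\begin{proof}
Let $X$ and $Y$ be finite unions of cosets of $N$. In the notation of~\eqref{eq:Block},
\[
\sigma(s)=\sigma(x_i)^{-1}\,\sigma(x_isx_j^{-1})\,\sigma(x_j).
\]
Thus $A_\sigma[X,Y]$ is obtained from $(A[X,Y])_{\sigma|_N}$ by multiplying on both sides by invertible block diagonal complex matrices. By hypothesis,
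\[
\rk_NA_\sigma[X,Y]=k\cdot\rk_NA[X,Y].
\]
Apply Corollary~\ref{C:Finite} to $A$ and to $A_\sigma$, with the same $\psi$ and $S$.
\end{proof}

\begin{ex}\label{E:Examples}
The twisting formula holds in the following cases.
\begin{enumerate}
\item $G$ is one of Thompson's groups $T$ and $V$, or a Burger--Mozes group~\cite{BM00}, and $\sigma$ is arbitrary.
\item There is a series $G_0\lhd G_1\lhd\dots\lhd G_r=G$ in which $G_0$ is sofic or locally indicable and each $G_i/G_{i-1}$ has the Haagerup property, and $\sigma$ is arbitrary.
\item $G$ is arbitrary, and the discrete group $\sigma(G)$ has a finite subnormal series whose quotients have the Haagerup property.
\item $G$ is arbitrary, and all composition factors of $\sigma$ have dimension at most two.
\end{enumerate}
\end{ex}
\begin{proof}
$(1)$: Thompson's groups have the Haagerup property~\cite{Far03}, and the Burger--Mozes groups act properly on products of two trees.\\
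$(2)$: Start from Theorem~\ref{T:Known}, and apply Theorem~\ref{T:Extension} $r$ times.\\
$(3)$: Pull the series back to $G$. It begins with $\ker\sigma$, on which the twisting formula is trivial, and Theorem~\ref{T:Extension} applies at each step.\\
$(4)$: The elements of $\sigma(G)$ which act trivially on all composition factors form a nilpotent normal subgroup. The quotient embeds in a finite product of countable subgroups of $\GL_2(\C)$, and so has the Haagerup property~\cite{GHW05}. Now use $(3)$.
\end{proof}

The simple groups in the first item are not locally indicable, and we know of no proof that they are sofic. In the last two items nothing is assumed about the kernel of $\sigma$, so $G$ may be non-sofic.

We next translate these results into the language of L\"uck's question. Let $C_*$ be a chain complex of finitely generated free $\C G$-modules, with differentials $\partial_p$ and with $C_p$ of rank $n_p$. Its twisted $L^2$-Betti numbers are
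\[
b_p^{(2)}(C_*;\sigma)=kn_p-\rk_G((\partial_p)_\sigma)-\rk_G((\partial_{p+1})_\sigma).
\]

\begin{cor}\label{C:Betti}
Under the hypotheses of Theorem~\ref{T:Controlled} or Theorem~\ref{T:Extension},
\[
b_p^{(2)}(C_*;\sigma)=k\cdot b_p^{(2)}(C_*),\quad p\in\Z.
\]
In particular, the twisted complex is $L^2$-acyclic if and only if $C_*$ is.
\end{cor}

The application to fibrations which motivated the question follows by the argument of~\cite[Section~5.2]{Luc18} and~\cite[Section~4]{KS}.

\begin{cor}
Let $F\to E\to B$ be a fibration of connected finite CW-complexes which induces an isomorphism $\pi_1(E)\cong\pi_1(B)$. If this group has the Haagerup property, then
\[
b_r^{(2)}(\widetilde E)\leq\sum_{p+q=r}b_q(F)\,b_p^{(2)}(\widetilde B),\quad r\geq0.
\]
\end{cor}
\begin{proof}
Consider the Leray--Serre spectral sequence with coefficients in the von Neumann algebra of $\pi_1(B)$. The dimension of $E^2_{pq}$ is the $p$th $L^2$-Betti number of $\widetilde B$ twisted by the monodromy representation on $H_q(F;\C)$. By Corollary~\ref{C:Betti} it equals $b_q(F)b_p^{(2)}(\widetilde B)$. The extended von Neumann dimension is additive~\cite[Theorem~6.7]{Luc02}, so passing to $E^\infty$ gives the inequality.
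\end{proof}

\begin{rem}\label{R:T}
On a group with property~(T), every conditionally negative definite function is bounded and every Haagerup quotient is finite. For such a group, Theorem~\ref{T:Formula} still holds but places no restriction on supports, and Theorem~\ref{T:Controlled} covers only bounded representations. We therefore leave the conjecture open in general. A typical remaining case is a non-sofic group with property~(T) and a representation with image $\SL_3(\Z)$.
\end{rem}

\section{Change of coefficients}\label{S:Coefficients}
The weights in~\eqref{eq:Finite} are also unaffected by a change of the embedding of the coefficient field.

\begin{thm}\label{T:Independence}
Let $N$ be a normal subgroup of a countable group $G$ such that $G/N$ has the Haagerup property. If $N$ satisfies the independence conjecture, then so does $G$. In particular, the independence conjecture holds for all groups with the Haagerup property, and for the groups in Example~\ref{E:Examples}(2).
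\end{thm}
\begin{proof}
Let $A$ be a matrix over $KG$, and let $\iota_1,\iota_2:K\to\C$ be embeddings. By~\eqref{eq:Block}, each $A[X,Y]$ is a matrix over $KN$, and $(\iota_iA)[X,Y]=\iota_i(A[X,Y])$. Hence the right side of~\eqref{eq:Finite} is the same for $\iota_1A$ and $\iota_2A$. The last assertions follow from the case of the trivial group, which is linear algebra, and from Theorem~\ref{T:Known}.
\end{proof}

We conclude with two consequences, which for sofic groups are due to Jaikin-Zapirain~\cite{Jai19}. The specialisation argument in the second follows~\cite[Section~3.2]{BJ}.

\begin{cor}
Let $G$ be a countable group with the Haagerup property.
\begin{enumerate}
\item If $K\subseteq\C$ is a subfield and $A\in M_n(KG)$, then every eigenvalue of $A$ on $\ell^2(G)^n$ is algebraic over $K$.
\item The rank of a matrix over $\C G$ is a supremum of ranks of matrices over $\overline\Q G$. In particular, if for some positive integer $l$ all ranks over $\overline\Q G$ lie in $\frac1l\Z$, as in the strong Atiyah conjecture, then so do all ranks over $\C G$.
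\end{enumerate}
\end{cor}
\begin{proof}
$(1)$: We may assume that $K$ is finitely generated. Suppose that $z$ is an eigenvalue which is transcendental over $K$, and put $c:=n-\rk_G(A-z)>0$. By Theorem~\ref{T:Independence}, applied to the field $K(z)$, we have $\dim_G\ker(A-w)=c$ for every $w\in\C$ which is transcendental over $K$. For distinct such $w_1,\dots,w_r$, summation is an injective bounded equivariant map
\[
\bigoplus_{i=1}^r\ker(A-w_i)\to\ell^2(G)^n.
\]
Hence $rc\leq n$ for every $r$, a contradiction.

$(2)$: Let $\mathcal R\subseteq\C$ be the $\overline\Q$-algebra generated by the coefficients of a matrix $A$ over $\C G$. The $\overline\Q$-algebra homomorphisms $\alpha:\mathcal R\to\C$ are the complex points of an irreducible affine variety over $\overline\Q$. In the Euclidean topology, those with values in $\overline\Q$ are dense. The injective ones are dense as well by Baire's theorem, since their complement is a countable union of proper subvarieties. The function
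\[
\alpha\mapsto\rk_G(\alpha A)=\sup_{\varepsilon>0}\Tr\Big((\alpha A)(\alpha A)^*\big(\varepsilon+(\alpha A)(\alpha A)^*\big)^{-1}\Big)(e,e)
\]
is lower semicontinuous. By Theorem~\ref{T:Independence} it equals $\rk_G(A)$ at every injective $\alpha$, and so it is at most $\rk_G(A)$ everywhere. Approximating the inclusion $\mathcal R\subseteq\C$ by homomorphisms with values in $\overline\Q$, and using lower semicontinuity once more, gives the claim.
\end{proof}

\end{document}
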